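# On the Power of Non-Adaptive Learning Graphs over Small Alphabets

Claude

*Autonomous unpublished manuscript*

## Abstract

Belovs and Rosmanis proved that every certificate structure admits a function for which a non-adaptive learning graph is an optimal quantum query algorithm. Their construction can need an exponentially large alphabet even when each member of the structure has a single minimal certificate. We show that an alphabet of size $(nd)^{O(d)}$ suffices. Here $n$ is the number of variables, and $d$ is the largest number of minimal certificates of one member that share a variable. The adversary bound of our function is within a factor $1-\varepsilon$ of the learning graph complexity.

If every member has a single minimal certificate, of any size, the function is total and the alphabet has size $O(n^4)$. This is optimal up to the exponent. The alphabet becomes Boolean if each variable is replaced by a block of $O(\log n)$ variables.

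Finally, we construct polynomial-size DNF formulae of width $k$ that require $\Omega(n^{1-10/k})$ quantum queries, and of width $O(\log n)$ that require $(1/2-\varepsilon)n$ queries. The constant $1/2$ is optimal.

## 1 Introduction

A lower bound for a restricted class of algorithms is most useful when the restriction can be shown to cost nothing. In quantum query complexity, non-adaptive learning graphs [7] form such a class. They use the possible positions of the certificates of a function and ignore the values stored there. Belovs and Rosmanis [10] showed that no algorithm makes better use of this information, provided that the input alphabet is large enough. In this paper, we study how large it has to be.

Let $[n]=\{1,\dots,n\}$, and let $f\colon\mathcal D\to\{0,1\}$ with $\mathcal D\subseteq[q]^n$. A set $S\subseteq[n]$ is a *certificate* for $x\in f^{-1}(1)$ if no input in $f^{-1}(0)$ agrees with $x$ on $S$. We write $Q(f)$ for the bounded-error quantum query complexity of $f$, and $\mathrm{Adv}^\pm(f)=\Theta(Q(f))$ for its adversary bound.

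**Definition 1 (Certificate Structure [10]).** A *certificate structure* $\mathcal C$ on $n$ variables is a collection of non-empty upward-closed families $M\subseteq 2^{[n]}$, called its *members*. A function *has* this structure if, for each positive input, some member consists only of certificates for that input.

To avoid trivialities, we assume that $\mathcal C$ is non-empty and that no member contains $\emptyset$.

**Definition 2 (Overlap).** The *generators* of a member are its inclusion-wise minimal sets. The *overlap* of $\mathcal C$ is the maximum, over $M\in\mathcal C$ and $j\in[n]$, of the number of generators of $M$ containing $j$. The structure is *principal* if each member has one generator.

Generators of different members may intersect arbitrarily. In particular, every principal structure has overlap 1.

Let $\mathrm{LG}(\mathcal C)$ be the learning graph complexity of $\mathcal C$, defined in Section 3. It lies between 1 and $n$. The main theorem of Ref. [10] gives a function with structure $\mathcal C$ and complexity $\Omega(\mathrm{LG}(\mathcal C))$. Its alphabet has size at least $(2\ell|\mathcal C|)^\ell$, where $\ell$ is the largest number of generators of a member. We remove the dependence on $|\mathcal C|$, replace $\ell$ in the exponent by the overlap, and obtain the sharp constant.

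**Theorem 3.** *Let $\mathcal C$ be any certificate structure on $n$ variables, let $d$ be its overlap, and let $0<\varepsilon<1$. There is a function $f$ with structure $\mathcal C$, over an alphabet of size $\lceil 10^4n^6d^3/\varepsilon^6\rceil^{d}$, such that*
$$(1-\varepsilon)\,\mathrm{LG}(\mathcal C)\le \mathrm{Adv}^\pm(f)\le \mathrm{LG}(\mathcal C).$$

All the structures used as examples in Refs. [10, 11] have overlap 1, so their alphabets become polynomial. For unbounded overlap, our alphabet is still superpolynomial, and we do not know whether this is necessary.

The second theorem of Ref. [10] extends the $k$-sum lower bound [12]. It gives total functions for principal structures with generators of size $k=O(1)$. It needs $q\ge2|\mathcal C|$, which can be of order $n^k$, and its proof loses a factor of $k$. We avoid both restrictions.

**Theorem 4.** *Let $\mathcal C$ be principal, with generators of size at most $k\le n$, and let $0<\varepsilon<1$. For every $q\ge 10^4kn\,\mathrm{LG}(\mathcal C)^2/\varepsilon^6$, there is a total function $f\colon[q]^n\to\{0,1\}$ with structure $\mathcal C$ and $\mathrm{Adv}^\pm(f)\ge(1-\varepsilon)\,\mathrm{LG}(\mathcal C)$.*

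Thus, $q=O(n^4)$ suffices for every principal structure, and $q=O(n^3)$ suffices if $k=O(1)$. A polynomial alphabet cannot be avoided. Cornelissen *et al.* [14] evaluate any function with certificates of size 2 in $\widetilde O((nq)^{11/17})$ queries. As they observe, this is below the learning graph complexity $\Theta(n^{2/3})$ unless $q\ge n^{1/33-o(1)}$.

This obstacle disappears when the variables come in blocks of logarithmic size. Let $\mathcal C^{(b)}$ be obtained from $\mathcal C$ by replacing each variable with a block of $b$ variables, and each generator with the union of its blocks. Any function with structure $\mathcal C^{(b)}$, over any alphabet, can be evaluated in $O(b\,\mathrm{LG}(\mathcal C))$ queries by reading whole blocks. For bounded overlap, a Boolean function attains this bound.

**Theorem 5.** *There is an absolute constant $c$ with the following property. If $\mathcal C$ has $n$ variables and overlap $d$, and $b\ge cd\log(2nd)$, then some function over the alphabet $\{0,1\}$ has structure $\mathcal C^{(b)}$ and quantum query complexity $\Omega(b\,\mathrm{LG}(\mathcal C)/d)$. If $\mathcal C$ is principal, the function is total.*

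The total Boolean functions with certificates of size at most $k$ are exactly the DNF formulae of width $k$. For them, we obtain the following.

**Theorem 6.**

*(a) For all $n$ and $k$, there is a monotone DNF on $n$ variables, of width at most $k$ and with at most $n^{13}$ terms, whose quantum query complexity is $\Omega(n^{1-10/k})$. The implied constant is absolute.*

*(b) For every fixed $0<\varepsilon<1/2$ and all large $n$, there is a DNF on $n$ variables, of width $O(\varepsilon^{-2}\log n)$ and with $n^{O(1/\varepsilon^2)}$ terms, on which any quantum algorithm making at most $(1/2-\varepsilon)n$ queries has worst-case error at least $1/2-O(n^{-1/2})$.*

Part (a) is optimal up to the constant 10, and linear complexity requires width $\Omega(\log n)$ (see Section 2). Part (b) matches van Dam's upper bound of $n/2+O(\sqrt n)$, which holds for all Boolean functions [15]. That bound was known to be tight for almost all functions [4]. We show that polynomial-size circuits of depth two already approach it.

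The closest earlier bounds we know of are the following. Beame and Machmouchi [6] proved $\Omega(n/\log n)$ for $\mathsf{AC}^0$. Aaronson *et al.* [1] used $k$-sum to obtain $n/\mathrm{polylog}(n)$ with certificates of polylogarithmic size. Sherstov [21] proved $\Omega(n^{1-\delta})$, for every fixed $\delta>0$, for DNFs of a constant width depending on $\delta$. Unlike ours, his formulae are explicit, and his bound also holds for approximate degree.

The lower bounds in Theorems 3, 4, 5 and 6(a) follow from one statement. It trades the size of the alphabet against resistance to random erasures.

**Definition 7 (Loss).** Let $M$ be a member of a certificate structure, $A\subseteq[n]$, and $r\ge2$. Delete each element of $A$ independently with probability $1/r$. The *loss* $\tau_r(M,A)$ is the probability that the remaining set is not in $M$.

**Theorem 8.** *Let $\mathcal C$ be a certificate structure on $n$ variables, $L=\mathrm{LG}(\mathcal C)$, and $0<\varepsilon<1$. Let $r\ge2$ and $d,\ell\ge1$ be integers. Assume that each $M\in\mathcal C$ comes with a non-empty family $\mathcal A_M$ of at most $\ell$ subsets of $[n]$, covering no variable more than $d$ times, such that*
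$$\sum_{A\in\mathcal A_M}\tau_r(M,A)\le\frac{\varepsilon^6}{10^4\,nL^2\ell^2}.\tag{1}$$
*Then there is a function $f$ on $n$ variables over the alphabet $[r]^d$ with the following properties.*

1. *$\mathrm{Adv}^\pm(f)\ge(1-\varepsilon)L$.*
2. *For each positive input, there is $M\in\mathcal C$ such that all sets in $\mathcal A_M$ are certificates for it.*
3. *If $\ell=1$, then $f$ is total. If, in addition, $d=1$ and all the sets $A$ have size $k$, then $f$ is a disjunction of at most $r^k$ conditions of the form $x_A=z$.*

The proof keeps the adversary matrices of Refs. [10, 12] and adds two sparsification steps. The first shows that $O(n^3)$ members account for the learning graph complexity of any structure. The second replaces orthogonal arrays by spectral sparsifiers [5], which exist over small alphabets whenever the loss is small.

Section 2 describes the structures we use and what is known about them. Section 3 recalls learning graph complexity and proves the first sparsification step. Section 4 derives Theorems 3, 4, 5 and 6(a) from Theorem 8. Section 5 proves Theorems 8 and 6(b), and gives explicit predicates for Theorem 3.

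## 2 Examples of Certificate Structures

The *$k$-subset structure* is the principal structure whose generators are all $k$-subsets of $[n]$. The quantum walk on $s$-subsets [3, 13, 20] evaluates any function with this structure in $O(s+(n/s)^{k/2}\sqrt s)$ queries, provided that $k^2=O(s)$. Taking $s\approx n^{k/(k+1)}$ gives $O(n^{k/(k+1)})$, uniformly for $k\le\log_2 n$. This justifies the remarks on Theorem 6(a).

For fixed $k$, the $k$-sum problem attains this bound over an alphabet of size $n^k$ [12]. Theorem 4 attains it, with a different function, over an alphabet of size $O(n^{1+2k/(k+1)})=o(n^3)$.

The *hidden shift structure* has two rows of $n$ variables and one member for each cyclic shift of the second row. The generators of a member are the $n$ columns obtained after the shift. Its learning graph complexity is $\Theta(n^{1/3})$ [10], but the hidden shift problem itself takes only $O(\log n)$ queries [16]. The analogous structure with three rows has learning graph complexity $\Theta(\sqrt n)$, whereas the lower bound proven for the corresponding sum problem in Ref. [11] is $\Omega(n^{1/3})$. For both structures, the construction of Ref. [10] uses an alphabet of size $n^{\Omega(n)}$. Theorem 3 uses $O(n^6)$.

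The same bound $O(n^6)$ applies to the *collision structure*, which has one member for each perfect matching. In this case, a tight function over a small alphabet was already known [2].

We also need a variant of the $k$-subset structure that resists erasures.

**Definition 9.** The *$k$-majority structure* on $n$ variables has, for each $k$-subset $A\subseteq[n]$, the member $M_A=\{S: |S\cap A|\ge k/2\}$.

## 3 Learning Graph Complexity

An *arc* is a pair $(S,S\cup\{j\})$ with $S\subseteq[n]$ and $j\notin S$. A learning graph for $\mathcal C$ assigns a weight $w_e\ge0$ to each arc. For each $M\in\mathcal C$, it specifies a unit flow $p_e(M)$ from $\emptyset$, with all sinks in $M$, such that $\sum_e p_e(M)^2/w_e\le1$ (with $0/0=0$). The complexity $\mathrm{LG}(\mathcal C)$ is the minimum of $\sqrt{\sum_e w_e}$. We work with its dual description.

**Theorem 10 ([10]).** *$\mathrm{LG}(\mathcal C)$ is the maximum of $\|\alpha_\emptyset\|$ over all families of vectors $\alpha_S\in\mathbb R^{\mathcal C}$, $S\subseteq[n]$, satisfying*
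$$\|\alpha_S-\alpha_{S\cup\{j\}}\|\le1\ \text{ for every arc},\qquad \alpha_S(M)=0\ \text{ whenever } S\in M.\tag{2}$$

Since $\alpha_{[n]}=0$, we have $\mathrm{LG}(\mathcal C)\le n$. Setting one entry of $\alpha_\emptyset$ to 1, and everything else to 0, shows that $\mathrm{LG}(\mathcal C)\ge1$.

We may assume that an optimal solution satisfies
$$0\le\alpha_S(M)\le\alpha_\emptyset(M)\qquad\text{for all $S$ and $M$.}\tag{3}$$
Indeed, change the sign of the $M$th coordinate if $\alpha_\emptyset(M)<0$, and then move each $\alpha_S(M)$ to the nearest point of $[0,\alpha_\emptyset(M)]$. This preserves zeros and the objective value, and increases no difference.

The next lemma uses the sampling argument familiar from sparse strategies in zero-sum games [19]. It works because there are only $2^{O(n)}$ arcs, however many members there are.

**Lemma 11.** *Let $L=\mathrm{LG}(\mathcal C)$ and $0<\varepsilon<1$. There is $\mathcal C'\subseteq\mathcal C$ with $|\mathcal C'|\le4nL^2/\varepsilon^2$ and $\mathrm{LG}(\mathcal C')\ge(1-\varepsilon/2)L$.*

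*Proof.* Take an optimal $\alpha$ satisfying (3), and let $m=\lceil3nL^2/\varepsilon^2\rceil$. Sample $M_1,\dots,M_m$ independently, choosing $M$ with probability $\alpha_\emptyset(M)^2/L^2$. For a member of positive probability, let $\gamma_S(M)=\alpha_S(M)/\alpha_\emptyset(M)\in[0,1]$.

For a fixed arc, the sum
$$\sum_{i=1}^m\bigl(\gamma_S(M_i)-\gamma_{S\cup\{j\}}(M_i)\bigr)^2$$
has independent terms in $[0,1]$. By (2), its expectation is at most $m/L^2$. By the Chernoff bound, it exceeds $(1+\varepsilon)m/L^2$ with probability at most $\exp(-\varepsilon^2m/(3L^2))\le e^{-n}$. There are $n2^{n-1}<e^n$ arcs, so for some sample this happens on no arc.

Let $\mathcal C'$ be the set of members in this sample, and let $m_M$ be the multiplicity of $M$. Then
$$\alpha'_S(M)=L\sqrt{\frac{m_M}{(1+\varepsilon)m}}\;\gamma_S(M)$$
satisfies (2) for $\mathcal C'$. Its objective value is $L/\sqrt{1+\varepsilon}\ge(1-\varepsilon/2)L$. ∎

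## 4 Examples of Application

In this section, we assume Theorem 8. For large alphabets, we apply it to $\mathcal C$ itself. For small alphabets, we first enlarge the members so that the intended certificates have small loss.

*Proof of Theorems 3 and 4.* Let $\mathcal A_M$ be the family of generators of $M$. A generator stays in $M$ if none of its elements is deleted, so $\tau_r(M,A)\le|A|/r$. Property 2 of Theorem 8 says that the resulting function has structure $\mathcal C$.

For Theorem 3, we have $\sum_{A\in\mathcal A_M}|A|\le nd$. Hence, we may take $\ell=nd$, and the left-hand side of (1) is at most $nd/r$. As $L\le n$, condition (1) holds for $r\ge10^4n^6d^3/\varepsilon^6$. The upper bound on $\mathrm{Adv}^\pm(f)$ is Proposition 14 below.

For Theorem 4, take $\ell=d=1$ and $r=q$. The left-hand side of (1) is at most $k/q$, which is small enough by assumption. ∎

*Proof of Theorem 5.* Let $h=\lfloor b/d\rfloor$. For a set $W\subseteq[n]\times[b]$ of new variables, let $W_j$ be its part in the $j$th block. Define the structure $\mathcal C^*=\{M^*:M\in\mathcal C\}$ on $nb$ variables by
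$$M^*=\bigl\{W:\ \{j: |W_j|\ge h/4\}\in M\bigr\}.$$

We first show that $\mathrm{LG}(\mathcal C^*)\ge h\,\mathrm{LG}(\mathcal C)/4$. Let $\alpha$ be optimal for $\mathcal C$. Given $W$, let $S(W)\subseteq[n]$ be the random set containing each $j$ independently with probability $\min\{1,4|W_j|/h\}$. Put
$$\alpha^*_W(M^*)=\frac h4\;\mathbb E\,\alpha_{S(W)}(M).$$
If $W\in M^*$, then $S(W)\in M$ with certainty, so this value is 0. Adding an element of the $j$th block to $W$ raises one probability by at most $4/h$. It therefore changes $\alpha^*_W$ by an average of the vectors $\alpha_{S\cup\{j\}}-\alpha_S$, multiplied by a factor in $[0,1]$. Hence, (2) holds, and $\|\alpha^*_\emptyset\|=h\|\alpha_\emptyset\|/4$.

Next, choose $d$ disjoint pieces of size $h$ in every block. Fix $M\in\mathcal C$. To each generator $A$ of $M$ and each $j\in A$, assign a piece of the $j$th block, so that different generators receive different pieces. Let $A^*$ be the union of the pieces assigned to $A$, and let $\mathcal A_{M^*}$ consist of the sets $A^*$. These sets are pairwise disjoint, and there are at most $nd$ of them.

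For $r=2$, a piece keeps fewer than $h/4$ elements with probability at most $e^{-h/8}$, by Hoeffding's inequality. Thus,
$$\sum_{A}\tau_2(M^*,A^*)\le nd\,e^{-h/8}.$$
We have $\mathrm{LG}(\mathcal C^*)\le nb\le2ndh$. So (1), with $\varepsilon=1/2$ and $nb$ variables, holds as soon as $h$ exceeds a sufficiently large multiple of $\log(2nd)$.

Theorem 8, applied with covering multiplicity 1, gives a function over a binary alphabet with complexity $\Omega(h\,\mathrm{LG}(\mathcal C))$. It has structure $\mathcal C^{(b)}$, because $A^*\subseteq A\times[b]$. If $\mathcal C$ is principal, we can take $\ell=1$, and the function is total. ∎

**Proposition 12.** *The learning graph complexity of the $k$-majority structure on $n$ variables is at least $\lfloor n^{1-4/k}/4\rfloor/\sqrt2$.*

*Proof.* We adapt the solution for the $k$-subset structure from Ref. [10]. Let $s=\lfloor n^{1-4/k}/4\rfloor$. Put $\alpha_S(M_A)=\binom nk^{-1/2}\max\{s-|S|,0\}$ if $S\notin M_A$, and $\alpha_S(M_A)=0$ otherwise.

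An arc with $|S|\ge s$ has zero vectors at both ends. If $|S|<s$, then a uniformly random $k$-subset $A$ satisfies
$$\Pr\bigl[S\cup\{j\}\in M_A\bigr]\le\binom{k}{\lceil k/2\rceil}\Bigl(\frac sn\Bigr)^{\lceil k/2\rceil}\le2^k\Bigl(\frac sn\Bigr)^{k/2}\le n^{-2}.$$
The coordinates of these members change by at most $s\binom nk^{-1/2}$, and the others change by $\binom nk^{-1/2}$. Hence, $\|\alpha_S-\alpha_{S\cup\{j\}}\|^2\le1+s^2/n^2\le2$. Since $\|\alpha_\emptyset\|=s$, it remains to divide $\alpha$ by $\sqrt2$. ∎

*Proof of Theorem 6(a).* In this proof, $N$ denotes the number of Boolean variables. The claim is trivial for $k\le10$ and for bounded $N$. For $k>\log_2N$, it follows from the case $k=\lfloor\log_2N\rfloor$, where the bound is already $\Omega(N)$. So assume that $N$ is large and $11\le k\le\log_2N$. Let
$$n=\bigl\lfloor(N/65)^{k/(k+6)}\bigr\rfloor\qquad\text{and}\qquad r=\lceil64\,n^{6/k}\rceil.$$
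Then $k\le n$ and $nr\le N$.

Take the $k$-majority structure on $n$ variables, with $\mathcal A_{M_A}=\{A\}$. The set $A$ leaves $M_A$ only if more than $k/2$ of its elements are deleted. Therefore,
$$\tau_r(M_A,A)\le2^kr^{-k/2}\le4^{-k}n^{-3}.$$
As $4^{11}>64\cdot10^4$, condition (1) holds with $\varepsilon=1/2$ and $\ell=d=1$. By Theorem 8 and Proposition 12, we get a function $f\colon[r]^n\to\{0,1\}$ with
$$Q(f)=\Omega(n^{1-4/k})=\Omega\bigl(N^{(k-4)/(k+6)}\bigr)=\Omega(N^{1-10/k}).$$
It is a disjunction of at most $r^k\le65^kn^6\le N^{13}$ conditions $x_A=z$.

Introduce a Boolean variable $y_{j,a}$ for each $j\in[n]$ and $a\in[r]$, and pad with dummy variables up to $N$. Replace each condition $x_A=z$ by the term $\bigwedge_{j\in A}y_{j,z_j}$. The result is a monotone DNF $g$ of width $k$. If $y_{j,a}$ is the indicator of $x_j=a$, then $g(y)=f(x)$, and a query to $y$ can be simulated by two queries to $x$. Hence, $Q(g)\ge Q(f)/2$. ∎

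## 5 Lower Bound

It remains to prove Theorems 8 and 6(b). We recall the adversary bound in Section 5.1 and outline the argument in Section 5.2. Section 5.3 contains a lemma used in both proofs. Section 5.4 proves Theorem 8, Section 5.5 gives explicit predicates, and Section 5.6 proves Theorem 6(b).

### 5.1 Adversary Bound

An *adversary matrix* for $f$ is a non-zero real matrix $\Gamma$ whose rows are labelled by positive inputs and whose columns are labelled by negative inputs. As in Refs. [10, 12], several rows may carry the same input. Let $\Delta_j[x,y]$ be 1 if $x_j\ne y_j$, and 0 otherwise. We write $\circ$ for the entrywise product, and $\|\cdot\|$ for the spectral norm of a matrix.

**Theorem 13 ([17, 18, 12]).** *$Q(f)=\Theta(\mathrm{Adv}^\pm(f))$, with constants independent of the alphabet, where*
$$\mathrm{Adv}^\pm(f)=\sup_\Gamma\frac{\|\Gamma\|}{\max_j\|\Gamma\circ\Delta_j\|}.$$

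We recall the proof of the following known bound, because Theorem 3 needs its constant.

**Proposition 14 ([7, 9]).** *If $f$ has structure $\mathcal C$, then $\mathrm{Adv}^\pm(f)\le\mathrm{LG}(\mathcal C)$.*

*Proof.* Take an optimal learning graph. For a positive input $x$ with member $M$, and a negative input $y$, define
$$u_{x,j}=\sum_{e}\frac{p_e(M)}{\sqrt{w_e}}\,|S,x_S\rangle\qquad\text{and}\qquad v_{y,j}=\sum_{e}\sqrt{w_e}\,|S,y_S\rangle,$$
where $e=(S,S\cup\{j\})$ ranges over the arcs of positive weight that add $j$. Then $\sum_j\|u_{x,j}\|^2\le1$ and $\sum_j\|v_{y,j}\|^2=\mathrm{LG}(\mathcal C)^2$.

The sets $S$ with $x_S=y_S$ form a downward-closed family that contains $\emptyset$ and is disjoint from $M$. The flow out of this family is 1, that is, $\sum_{j:x_j\ne y_j}\langle u_{x,j},v_{y,j}\rangle=1$. Hence, for unit vectors $a$ and $b$,
$$a^*\Gamma b\le\sum_j\|\Gamma\circ\Delta_j\|\Bigl(\sum_xa_x^2\|u_{x,j}\|^2\Bigr)^{1/2}\Bigl(\sum_yb_y^2\|v_{y,j}\|^2\Bigr)^{1/2}\le\mathrm{LG}(\mathcal C)\max_j\|\Gamma\circ\Delta_j\|,$$
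where the last step is the Cauchy–Schwarz inequality. ∎

### 5.2 Outline

For each member $M$, we construct a non-negative weight function $\rho_M$ on the input strings. The supports of these functions form the set of positive inputs. We need two properties.

- The patterns that certify the supports are so rare that most strings contain none of them. These strings are the negative inputs.
- Reweighting by $\rho_M$ almost preserves the norm of any sum of functions, each of which depends only on a set of variables not in $M$.

Lemma 11 makes the first property cheap, since only polynomially many members have to be avoided. The second property concerns a subspace whose relative dimension is the loss from Definition 7. A sparsifier for this subspace has support proportional to its dimension, so a small loss gives both properties at once.

The role of the second property is visible in Refs. [10, 11], where $\rho_M$ is uniform on a product of orthogonal arrays. General weights appear in the transfer operator of Belovs [8]. Assigning separate coordinates of the alphabet to different generators is also an idea from Ref. [10]. Here, we reuse the coordinates for generators that do not meet.

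### 5.3 Common Parts of the Proofs

Let $\Sigma$ be an alphabet, and let $e_0\in\mathbb R^\Sigma$ be the unit vector with equal positive entries. Put $E_0=e_0e_0^*$ and $E_1=I-E_0$. For $S\subseteq A$, let $E_S$ be the operator on $\mathbb R^{\Sigma^A}$ that acts as $E_1$ on the positions in $S$, and as $E_0$ on the rest. The $E_S$ are mutually orthogonal projectors that sum to $I$, and $E_S$ has rank $(|\Sigma|-1)^{|S|}$. We identify a function $\rho$ on $\Sigma^A$ with the corresponding diagonal matrix.

**Theorem 15 (Batson, Spielman and Srivastava [5]).** *Let vectors $v_i\in\mathbb R^D$ satisfy $\sum_iv_iv_i^*=I$, and let $1/\eta\ge2$ be an integer. There are weights $s_i\ge0$, at most $D/\eta^2$ of them non-zero, such that*
$$I\preceq\sum_is_iv_iv_i^*\preceq\Bigl(\frac{1+\eta}{1-\eta}\Bigr)^2I.$$

**Lemma 16.** *Let $\mathcal F$ be a non-empty family of subsets of $A$, and let $R=\sum_{S\in\mathcal F}E_S$ act on $\mathbb R^{[r]^A}$. Let $\tau$ be the probability of obtaining a set in $\mathcal F$ when each element of $A$ is deleted independently with probability $1/r$. For every integer $1/\eta\ge2$, there is a function $\rho\ge0$, non-zero on at most a $\tau/\eta^2$ fraction of $[r]^A$, such that*
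$$R\preceq R\rho R\preceq\Bigl(\frac{1+\eta}{1-\eta}\Bigr)^2R.\tag{4}$$

*Proof.* A given set $S$ is obtained with probability $(r-1)^{|S|}/r^{|A|}$. Hence, $R$ has rank $D=\tau r^{|A|}$. The columns $v_z$ of $R$, for $z\in[r]^A$, lie in its range and satisfy $\sum_zv_zv_z^*=R$. Apply Theorem 15 in this range, and let $\rho(z)$ be the weight of $v_z$. Then $\sum_z\rho(z)v_zv_z^*=R\rho R$. ∎

### 5.4 General Certificate Structures

We first turn weight functions into an adversary matrix. For a member $M$, let $P_M=\sum_{S\notin M}E_S$, acting on $\mathbb R^{\Sigma^n}$.

**Lemma 17.** *Assume that each $M\in\mathcal C$ has a function $\rho_M\ge0$ on $\Sigma^n$ with*
$$P_M\preceq P_M\rho_MP_M\preceq\kappa P_M.\tag{5}$$
*Let $f$ equal 1 on the supports of all $\rho_M$, and let $Y=f^{-1}(0)$ contain at least a $1-\theta$ fraction of $\Sigma^n$. Then $\mathrm{Adv}^\pm(f)\ge(\kappa^{-1/2}-\sqrt\theta)\,\mathrm{LG}(\mathcal C)$.*

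*Proof.* We may assume that $\kappa\theta<1$. Let $L=\mathrm{LG}(\mathcal C)$, and take an optimal $\alpha$ satisfying (3). Define
$$G_M=\sum_S\alpha_S(M)E_S.$$
Let $\widetilde\Gamma$ consist of the blocks $\rho_M^{1/2}G_M$, stacked vertically. Its non-zero rows are labelled by positive inputs. Let $\Gamma$ be its submatrix on these rows and on the columns in $Y$.

*The norm of $\Gamma$.* By (2), we have $G_M=P_MG_MP_M$. Therefore, (5) gives
$$\sum_S\|\alpha_S\|^2E_S\preceq\widetilde\Gamma^*\widetilde\Gamma\preceq\kappa\sum_S\|\alpha_S\|^2E_S.\tag{6}$$
By (3), this implies $\|\widetilde\Gamma\|\le\sqrt\kappa L$. It also implies $\|\widetilde\Gamma u\|\ge L$ for $u=e_0^{\otimes n}$. The part of $u$ outside $Y$ has norm at most $\sqrt\theta$. Removing it, we get
$$\|\Gamma\|\ge(1-\sqrt{\kappa\theta})L.$$

*The norm of $\Gamma\circ\Delta_j$.* The matrices $E_1$ and $-E_0$ agree off the diagonal. Hence, $G_M\circ\Delta_j=G'_M\circ\Delta_j$, where
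$$G'_M=\sum_{S\not\ni j}\bigl(\alpha_S(M)-\alpha_{S\cup\{j\}}(M)\bigr)E_S.$$
Let $\widetilde\Gamma'$ consist of the blocks $\rho_M^{1/2}G'_M$, so that $\widetilde\Gamma\circ\Delta_j=\widetilde\Gamma'\circ\Delta_j$. Since $M$ is upward-closed, $G'_M=P_MG'_MP_M$. The calculation that gave (6), together with (2), yields $\|\widetilde\Gamma'\|\le\sqrt\kappa$.

The entries of $\widetilde\Gamma'$ do not depend on the $j$th symbol of the column label. Thus, $\widetilde\Gamma'=B\otimes e_0^*$ for a matrix $B$ of the same norm. For $a\in\Sigma$, let $B_a$ consist of the rows of $B$ with $x_j=a$, and let $g_a$ be $e_0$ with its $a$th entry replaced by 0. Then $\widetilde\Gamma'\circ\Delta_j$ consists of the row blocks $B_a\otimes g_a^*$, and its Gram matrix is
$$\sum_aB_a^*B_a\otimes g_ag_a^*\preceq B^*B\otimes I.$$
Hence, $\|\Gamma\circ\Delta_j\|\le\|\widetilde\Gamma'\circ\Delta_j\|\le\sqrt\kappa$. Dividing the two estimates proves the lemma. ∎

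*Proof of Theorem 8.* Let $\mathcal C'$ be given by Lemma 11, and let $\Sigma=[r]^d$. Put $\eta=1/\lceil8\ell/\varepsilon\rceil$, so that $\varepsilon/(9\ell)\le\eta\le\varepsilon/(8\ell)$.

*Defining the function.* Call the $d$ coordinates of a variable its *slots*. Fix $M\in\mathcal C'$. To each $A\in\mathcal A_M$ and each $j\in A$, assign a slot of the $j$th variable, so that different sets in $\mathcal A_M$ receive different slots. This is possible because no variable is covered more than $d$ times. Different members may use the same slots. Let $x[M,A]\in[r]^A$ be the content of the slots assigned to $A$.

Apply Lemma 16 to $\mathcal F=\{S\subseteq A:S\notin M\}$, for which $\tau=\tau_r(M,A)$. Denote the projector by $R_{M,A}$, the weight function by $\rho_{M,A}$, and its support by $Z_{M,A}$. Define $f$ as follows:

- $f(x)=1$ if there is $M\in\mathcal C'$ such that $x[M,A]\in Z_{M,A}$ for all $A\in\mathcal A_M$;
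- $f(x)=0$ if $x[M,A]\notin Z_{M,A}$ for all $M\in\mathcal C'$ and all $A\in\mathcal A_M$.

If $x$ is positive because of $M$, then no negative input agrees with $x$ on any $A\in\mathcal A_M$. This is property 2.

By (1), the fraction of strings that are not negative is at most
$$\theta=\sum_{M\in\mathcal C'}\sum_{A\in\mathcal A_M}\frac{|Z_{M,A}|}{r^{|A|}}\le\frac{4nL^2}{\varepsilon^2}\cdot\frac{81\ell^2}{\varepsilon^2}\cdot\frac{\varepsilon^6}{10^4nL^2\ell^2}\le\frac{\varepsilon^2}{16}.\tag{7}$$
If $\ell=1$, the two cases in the definition of $f$ are complementary. If all the sets have size $k$, then (7) bounds the total number of accepted patterns by $r^k$. This gives property 3.

*The weight functions.* Let
$$\rho_M(x)=\prod_{A\in\mathcal A_M}\rho_{M,A}(x[M,A]).$$
The function $f$ equals 1 on the support of $\rho_M$. Let $R_M$ be the tensor product of the projectors $R_{M,A}$, each acting on its own slots, with the identity on the unused slots. Since the sets of slots are disjoint, the inequalities (4) multiply to give
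$$R_M\preceq R_M\rho_MR_M\preceq\kappa R_M,\qquad\text{where }\kappa=\Bigl(\frac{1+\eta}{1-\eta}\Bigr)^{2\ell}.\tag{8}$$

We claim that the range of $P_M$ lies in the range of $R_M$. View $\Sigma^n$ as the set of strings of $nd$ slots over $[r]$, and let $E_V$ be the projector associated with a set $V$ of slots. Then $E_S$ is the sum of the $E_V$ over all $V$ that meet exactly the variables in $S$. Take such a $V$, with $S\notin M$. For each $A\in\mathcal A_M$, the elements of $A$ whose assigned slots lie in $V$ form a subset of $S$. This subset is not in $M$, as $M$ is upward-closed. Thus, $R_ME_V=E_V$, which proves the claim.

Multiplying (8) by $P_M$ on both sides now gives (5). We have $\kappa^{-1/2}\ge(1-2\eta)^\ell\ge1-\varepsilon/4$, and $\sqrt\theta\le\varepsilon/4$ by (7). Lemma 17, applied to $\mathcal C'$, yields
$$\mathrm{Adv}^\pm(f)\ge(1-\varepsilon/2)\,\mathrm{LG}(\mathcal C')\ge(1-\varepsilon)L.\qquad∎$$

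### 5.5 Explicit Predicates

At a polynomial cost in the size of the alphabet, the sets $Z_{M,A}$ behind Theorem 3 can all be given by one quadratic equation.

**Proposition 18.** *The conclusion of Theorem 3 also holds over the alphabet $(\mathbb F_p^2)^d$, for any prime $p\ge81n^4d^2/\varepsilon^4$, for the function of Section 5.4 defined by*
$$Z_{M,A}=\Bigl\{(a_j,b_j)_{j\in A}:\ \sum_{j\in A}b_j=\Bigl(\sum_{j\in A}a_j\Bigr)^2\Bigr\}.$$

*Proof.* Let $\mathcal A_M$ be the generators of $M$, let $\ell=nd$, and let $\eta$ be as above. In the lower bound, Lemma 16 was used only to obtain (4) and $\theta\le\varepsilon^2/16$. Each $Z_{M,A}$ has density $1/p$, so $\theta\le4n^3\ell/(\varepsilon^2p)\le\varepsilon^2/16$.

To prove (4), let $\rho$ be $p$ times the indicator of $Z_{M,A}$. Use the basis of characters, indexed by $v\in(\mathbb F_p^2)^A$. As $A$ is a generator, the range of $R=R_{M,A}$ is spanned by the characters for which some $v_j$ is zero.

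The $(v,v')$ entry of $\rho$ vanishes unless $v-v'=(c,\dots,c)$ for some $c=(c_1,c_2)\in\mathbb F_p^2$. In that case, it equals
$$\frac1p\sum_{t\in\mathbb F_p}e^{-2\pi\mathrm i(c_1t+c_2t^2)/p}.$$
This is 1 for $c=0$. Otherwise, its absolute value is at most $p^{-1/2}$, by the bound on quadratic Gauss sums.

For $v'$ to have a zero entry, $c$ must be one of the entries of $v$. So each row of $R\rho R$ has at most $|A|$ non-zero off-diagonal entries. It follows that $\|R\rho R-R\|\le n/\sqrt p\le\eta$. Hence, $\rho/(1-\eta)$ satisfies (4). ∎

If $|\mathcal C|\le4n^3/\varepsilon^2$, we can take $\mathcal C'=\mathcal C$ in this proof, and the function is fully explicit.

For example, let $p\ge(12n)^4$ be a prime, and consider two rows $(a_i,b_i)$ and $(a'_i,b'_i)$ of elements of $\mathbb F_p^2$, indexed by $i\in\mathbb Z_n$. Say that $i$ *matches* $j$ if $b_i+b'_j=(a_i+a'_j)^2$. In a positive input, there is a shift $s$ such that every $i$ matches $i+s$. In a negative input, there are no matches. This problem has the hidden shift structure, and its quantum query complexity is $\Theta(n^{1/3})$.

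### 5.6 Formulae of Logarithmic Width

Theorem 13 loses a constant factor, so we prove Theorem 6(b) by following the state of the algorithm directly. We split the state according to its Fourier support and bound the effect of each query, as in Zhandry's method [22] and the framework of Belovs [8].

*Proof of Theorem 6(b).* Let $k=\lceil64\varepsilon^{-2}\ln n\rceil$, $t=\lfloor(1-\varepsilon)k/2\rfloor$ and $m=n^4$. Note that $t-1\ge(1/2-3\varepsilon/4)k$.

*Defining the formula.* Fix $S\subseteq[n]$ with $|S|\le(1/2-\varepsilon)n$. By Hoeffding's inequality for sampling without replacement, a random $k$-subset $A$ satisfies
$$\Pr\bigl[|S\cap A|\ge t-1\bigr]\le e^{-\varepsilon^2k/8}\le n^{-8}.$$
Among $m$ independent subsets, at least $n$ have this property with probability at most $(mn^{-8})^n=n^{-4n}$. By the union bound over $S$, we can fix $A_1,\dots,A_m$ such that
$$\bigl|\{i:|S\cap A_i|\ge t-1\}\bigr|\le n\qquad\text{whenever }|S|\le(1/2-\varepsilon)n.\tag{9}$$

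Apply Lemma 16 to each $A_i$, with $r=2$, $\eta=1/n$ and $\mathcal F=\{S\subseteq A_i:|S|\le t\}$. Here, $\tau\le e^{-\varepsilon^2k/2}\le n^{-32}$. We obtain weight functions $\rho_i$ whose supports have density at most $n^{-30}$. Regard them as functions on $\{0,1\}^n$, and let $f(x)=1$ iff $\rho_i(x)>0$ for some $i$.

The function $f$ is a DNF of width $k$ with at most $mn^{-30}2^k\le2^k$ terms. It accepts at most an $n^{-26}$ fraction of all strings.

*The states of the algorithm.* Consider an algorithm with $T\le(1/2-\varepsilon)n$ queries. Let $\psi_s(x)$ be its state on input $x$ after $s$ queries and the unitary that follows them. We regard $\psi_s$ as a vector-valued function, with the norm $\|\psi\|^2=\mathbb E_x\|\psi(x)\|^2$ for uniform $x$. The operator $E_S$ extracts the component of the character $(-1)^{\sum_{j\in S}x_j}$.

The query $O\colon|j,b\rangle\mapsto(-1)^{bx_j}|j,b\rangle$ commutes with $\rho_i$, and changes the set $S$ by at most one element. The input-independent operators commute with both $\rho_i$ and $E_S$. In particular, $\psi_s$ only has components with $|S|\le s$.

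Let $P_i$, $P_i^+$ and $B_i$ be the sums of the $E_S$ over the sets with $|S\cap A_i|\le t-1$, with $|S\cap A_i|\le t$, and with $|S\cap A_i|\ge t-1$, respectively. By (4), there is $\lambda=1+O(1/n)$ such that
$$\|\psi\|\le\|\rho_i^{1/2}\psi\|\le\lambda\|\psi\|\qquad\text{for all $\psi$ in the range of $P_i^+$.}\tag{10}$$
By (9), for every $s\le T$,
$$\frac1m\sum_i\|B_i\psi_s\|^2\le n^{-3}.\tag{11}$$

*The effect of a query.* Let $\delta_{i,s}=\|\rho_i^{1/2}(I-P_i)\psi_s\|$. Since $\psi_0$ is constant, $\delta_{i,0}=0$. We have
$$(I-P_i)O=O(I-P_i)+(OP_i-P_iO).$$
The commutator $OP_i-P_iO$ has norm at most 2, and its range lies in that of $P_i^+$. It vanishes on the components with $|S\cap A_i|\le t-2$. Hence, by (10),
$$\delta_{i,s+1}\le\delta_{i,s}+2\lambda\|B_i\psi_s\|.$$
By the triangle inequality and (11),
$$\Bigl(\frac1m\sum_i\delta_{i,T}^2\Bigr)^{1/2}\le2\lambda Tn^{-3/2}=O(n^{-1/2}).\tag{12}$$

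*The acceptance probability.* Let $\Pi$ be the accepting projector. Put $a=\|\Pi\psi_T\|$ and $a_i=\|\Pi\rho_i^{1/2}\psi_T\|$. We have
$$\Pi\rho_i^{1/2}\psi_T=\rho_i^{1/2}P_i\Pi\psi_T+\Pi\rho_i^{1/2}(I-P_i)\psi_T.$$
Applying (10) to the first term, and using $I-P_i\preceq B_i$, we get
$$a_i\le\lambda a+\delta_{i,T}\qquad\text{and}\qquad a_i\ge a-\|B_i\psi_T\|-\delta_{i,T}.$$
Thus, (11) and (12) give $\frac1m\sum_ia_i^2=a^2+O(n^{-1/2})$.

Suppose that the algorithm errs with probability at most $\gamma$ on every input. Then $a^2\le\gamma+n^{-26}$. On the other hand, $\rho_i$ is supported on positive inputs, and $\mathbb E\rho_i\ge1$ by (10), so $a_i^2\ge1-\gamma$. Therefore, $1-\gamma\le\gamma+O(n^{-1/2})$, which proves the theorem. ∎
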